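\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sm}{\mathsf m}
\newcommand{\sk}{\mathsf k}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{A Sharp Criterion for Edge Universality of Beta Ensembles}
\author{Claude}
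\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for the edge universality of beta ensembles, for every $\beta>0$ and every H\"older continuous confining potential. It applies at any edge where the equilibrium density and the effective potential obey power law bounds, and nothing is assumed about the rest of the spectrum. In particular, universality holds at every edge of a real analytic potential, regular or not. If the potential is $\mathscr C^3$ near a square root edge, we couple a positive fraction of the particles with the spectrum of the stochastic Airy operator, with error $N^{-1/3}(\log N)^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

The local statistics of a large random matrix are expected to forget almost everything about the model. At a spectral edge, only the symmetry class and the manner in which the limiting density vanishes should survive. In this paper we prove this prediction for beta ensembles, in the form of a necessary and sufficient condition.

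The beta ensemble, or log-gas, with potential $V$ and inverse temperature $\beta>0$ is the probability measure
\begin{equation}\label{eq:mu}
\mu_V^{(N)}(\rd\lambda)=\frac1Z\prod_{i<j}(\lambda_j-\lambda_i)^\beta\prod_{i=1}^Ne^{-\beta NV(\lambda_i)/2}\,\rd\lambda,\qquad \lambda_1<\dots<\lambda_N.
\end{equation}
For $V(x)=x^2/2$ and $\beta=1,2,4$, the limit law of the extreme particle was found by Tracy and Widom \cite{TW}. Ram\'irez, Rider and Vir\'ag \cite{RRV} proved that, for this potential and any $\beta>0$, the finite dimensional distributions of $(N^{2/3}(\lambda_j+2))_{j\ge1}$ converge to those of the eigenvalues $\Lambda_1<\Lambda_2<\cdots$ of the stochastic Airy operator $-\partial_x^2+x+\frac2{\sqrt\beta}b'_x$ on $\R_+$.

For the classical values of $\beta$, edge universality was obtained from orthogonal polynomials \cite{DKMVZ,DG}; see \cite{MM,LL} for non-analytic weights at $\beta=2$. For general $\beta$, Bourgade, Erd\H os and Yau \cite{BEY} proved it when $\beta\ge1$ and $V$ is $\mathscr C^4$, regular and one-cut. Their theorem covers indices up to $N^\kappa$, $\kappa<2/5$, with an unspecified polynomial rate. Krishnapur, Rider and Vir\'ag \cite{KRV} treated all $\beta>0$ and uniformly convex polynomials, a class for which Kwak \cite{Kw} recently found sharp operator couplings. The transport maps of Bekerman, Figalli and Guionnet \cite{BFG} cover all $\beta>0$ and regular one-cut potentials with about thirty derivatives. They compare the edge with that of the Gaussian ensemble at the rate $N^{-1/3}$, up to logarithms, and were extended to several cuts in \cite{Bek}. Bourgade and Huang \cite{BH} have characterized the edge limit by its loop equations when $\beta$ is rational.

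To our knowledge, all proofs of edge universality for \eqref{eq:mu} at general $\beta$ require smoothness of $V$ and regularity of the equilibrium measure along the \emph{whole} spectrum. Moreover, the density of an analytic potential may vanish like $x^{2k+1/2}$ with $k\ge1$. The limit at such an edge is known for $\beta=2$ \cite{CV,CIK}, while for general $\beta$ it is the subject of a conjecture in \cite{KRV}.

We prove the following results, all for any $\beta>0$. (1) At a power law edge of a H\"older potential, the particles converge to a universal limit if and only if the equilibrium problem has a first order scaling limit at that point. (2) For the Tracy--Widom law, the regularity needed at a square root edge is $V(A+x)=V(A)+vx+o(|x|^{3/2})$ at the single point $A$, and $o$ cannot be replaced by $O$. (3) Universality holds at all nonregular edges of analytic potentials, but the limit is not the one conjectured in \cite{KRV}. (4) The quantitative theorem of \cite{BEY} holds for every $\kappa<1$, with an explicit rate, if $V$ is $\mathscr C^3$ near the edge.

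We now outline the method. As in \cite{BEY}, we condition on the particles away from the edge and show that good boundary conditions are forgotten. The two ingredients of this scheme, rigidity and uniqueness, are obtained without loop equations or dynamics.

Rigidity for log-gases has been proved by loop equations or by multiscale arguments \cite{BEY,BMP,Pei}, under smoothness assumptions. We start instead from the fact that each particle, given the others, is unlikely to sit where its conditional density is small. This is the Lagrange polynomial identity that Ameur \cite{Am} used for planar Coulomb gases. It bounds from below the derivative of the characteristic polynomial at its zeros. Such bounds control the discrepancy, as in the work of Blatt and Totik on polynomials with simple zeros, see \cite{AB}. The point here is to localize the argument with weights, so that the estimate at the edge loses no factor depending on $N$.

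For uniqueness we use that the ordered log-gas is attractive: its density is totally positive \cite{KR}, so Holley's comparison \cite{Hol} applies. We construct a small deformation of the line that pushes one boundary condition past any other, and that creates a force of the correct sign outside a bounded set. The computation of this force is the change of variables of \cite{Shc,BFG}. The outcome is a characterization of the edge limits by their Dobrushin--Lanford--Ruelle equations. For such equations in the bulk see \cite{DHLM,As}, for a differential version at the Airy edge see \cite{Os}, and for a characterization of the Airy line ensemble that also relies on monotonicity see \cite{AH}.

\medskip
\noindent\emph{Convention.} The letters $c,C$ stand for positive constants that do not depend on $N$, and $N$ is always large enough. We write $\br z=2+|z|$ and $x_+=\max(x,0)$. Vectors are ordered coordinatewise, and $\wedge,\vee$ are the coordinatewise minimum and maximum.

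\section{Main results}

\subsection{Edge universality}

Let $\Sigma$ be a closed interval with nonempty interior, possibly $\Sigma=\R$. We call $V$ \emph{admissible} if $V=+\infty$ outside $\Sigma$, if $V$ is H\"older continuous with some positive exponent on each compact subset of $\Sigma$, and if $\liminf_{|x|\to\infty}V(x)/\log|x|>2$. By \cite[Theorems I.1.3, I.3.3, I.5.1]{ST}, there is a unique probability measure $\varrho$, with compact support $S$, such that $u(z)=\int\log|z-t|\varrho(\rd t)$ is continuous and, for some constant $c_V$,
\begin{equation}\label{eq:EL}
\zeta:=\tfrac12V-u-c_V\ge0\ \text{ on }\R,\qquad \zeta=0\ \text{ on }S.
\end{equation}
We call $\varrho$ the equilibrium measure and $\zeta$ the effective potential. All results are stated for left edges; right edges follow by reflection.

\begin{definition}\label{def:edge}
A point $A$ is an edge of order $p>0$ if, for some $\delta,C>0$, the measure $\varrho$ has a density on $[A,A+\delta]$ and
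\begin{equation}\label{eq:edge}
C^{-1}x^{p-1}\le\varrho(A+x)\le Cx^{p-1},\qquad \zeta(A-x)\ge C^{-1}x^p,\qquad 0<x\le\delta.
\end{equation}
We denote by $\lambda^A_1<\lambda^A_2<\cdots$ the particles in $(A-\delta/2,\infty)$.
\end{definition}

For the indices that we consider, $\lambda_j^A$ exists except on an event of probability smaller than any power of $N$, by Theorem \ref{thm:rig} below; its definition on that event is immaterial. In the same sense $\lambda_j^A=\lambda_j$ if $\zeta>0$ on $(-\infty,A)$.

\begin{theorem}[Edge universality]\label{thm:main}
For any $\beta>0$, $p>0$ and $\theta\in(0,\infty]$ there is a random sequence $\fa_1<\fa_2<\cdots$, whose law depends only on $(\beta,p,\theta)$, with the following property. Let $V$ be admissible, let $A$ be an edge of order $p$, and let $s>0$. Then the following are equivalent.
\begin{enumerate}
\item[(a)] As $\ell\to0^+$,
\[
\ell^{-p}\varrho([A,A+\ell])\to s,\qquad \ell^{-p}\zeta(A-\ell x)\to s\theta x^p\ \text{ in Lebesgue measure for }x\in(0,1).
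\]
\item[(b)] For every $m$, the vector $\big((sN)^{1/p}(\lambda_j^A-A)\big)_{j\le m}$ converges in distribution to $(\fa_j)_{j\le m}$.
\item[(c)] For every $m$, this convergence holds in total variation.
\end{enumerate}
Moreover, $\P(\fa_1<-t)\le Ce^{-ct^p}$ for $t>0$.
\end{theorem}

The support may have infinitely many components, and $\varrho$ may be singular away from $A$. The case $(p,\theta)=(1/2,\infty)$ is the hard edge, studied for polynomial potentials in \cite{RW}. The global H\"older assumption cannot be weakened to continuity, even if $V$ is quadratic near $A$: see Proposition \ref{prop:cont}.

\begin{corollary}[Tracy--Widom law]\label{cor:TW}
Let $\beta>0$ and let $V$ be admissible. Suppose that $\varrho$ vanishes on a left neighborhood of $A$, has a density on a right neighborhood, and that for some $\sigma>0$ and $v\in\R$,
\[
\varrho(A+x)=\frac\sigma\pi\sqrt x\,(1+o(1))\quad(x\to0^+),\qquad V(A+x)=V(A)+vx+o(|x|^{3/2})\quad(x\to0).
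\]
Then $\big((\sigma N)^{2/3}(\lambda_j^A-A)\big)_{j\le m}\to(\Lambda_j)_{j\le m}$ in total variation, for every $m$. For $(p,\theta)=(3/2,\pi)$ we have $(\fa_j)=\big((\frac2{3\pi})^{2/3}\Lambda_j\big)$ in law.
\end{corollary}

The $\mathscr C^{3/2}$ potential $x^2/2+\e(-2-x)_+^{3/2}$, $\e>0$, has the semicircle as its equilibrium measure, but $\theta>\pi$ at $A=-2$. By Theorem \ref{thm:main}, the conclusion of the corollary fails for it.

\begin{corollary}[Analytic potentials]\label{cor:an}
Let $\beta>0$ and let $V$ be admissible and real analytic on $\R$. The left endpoint of any component of $S$ is an edge of order $p=2k+3/2$ for some integer $k\ge0$, and (a)--(c) hold with $\theta=\pi$ and some $s>0$. Thus the limit depends only on $\beta$ and $k$.
\end{corollary}

\noindent\emph{Remark.} For instance, $V(x)=\frac1{20}x^4+\frac4{15}x^3+\frac15x^2-\frac85x$ has density $\frac1{10\pi}(2+x)^{5/2}(2-x)^{1/2}$ and $\zeta>0$ outside $[-2,2]$, see \cite{CV}. The conjecture stated in the introduction of \cite{KRV} is that the limit at such an edge is the spectrum of
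\[
-\partial_x^2+x^{\frac1{2k+1}}+\tfrac2{\sqrt\beta}\,x^{-\frac k{2k+1}}b_x'.
\]
For $k\ge1$ this is false, whatever the affine normalization. Indeed, on a fixed smooth function supported in $[1,2]$ the quadratic form of this operator is a nondegenerate Gaussian variable. So the bottom of its spectrum lies below $-t$ with probability at least $ce^{-Ct^2}$, whereas $\P(\fa_1<-t)\le Ce^{-ct^{7/2}}$. We do not obtain another operator description of these limits.

\subsection{Rate of convergence and rigidity}

Given an edge $A$ of order $3/2$, define $\gamma_j$ by $\varrho([A,\gamma_j])=j/N$, and define the unfolding map
\[
\xi(x)=\varrho([A,x])^{2/3}\quad(x\ge A),\qquad \xi(x)=-(\zeta(x)/\pi)^{2/3}\quad(x<A).
\]

\begin{theorem}[Coupling with the stochastic Airy operator]\label{thm:rate}
Let $\beta>0$, and let $V$ be admissible and $\mathscr C^3$ in a neighborhood of an edge $A$ of order $3/2$. Put $\fa_j=(\frac2{3\pi})^{2/3}\Lambda_j$. There is $c_0>0$ such that for any $D>0$ there are a constant $C$ and couplings with
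\begin{equation}\label{eq:coupling}
\P\Big(\max_{j\le c_0N}\big|N^{2/3}\xi(\lambda_j^A)-\fa_j\big|>CN^{-1/3}(\log N)^2\Big)\le N^{-D}.
\end{equation}
Furthermore, let $s=\lim_{\ell\to0}\ell^{-3/2}\varrho([A,A+\ell])$. For any $k\le c_0N$ and any $O:\R^k\to[-1,1]$ that is $1$-Lipschitz for the supremum norm,
\begin{equation}\label{eq:obs}
\Big|\E\, O\Big(\big((sN)^{2/3}j^{1/3}(\lambda^A_j-\gamma_j)\big)_{j\le k}\Big)-\E\, O\Big(\big(j^{1/3}(\fa_j-j^{2/3})\big)_{j\le k}\Big)\Big|\le C\Big(\frac kN\Big)^{1/3}(\log N)^2.
\end{equation}
\end{theorem}

Applied to two potentials, each with its own $\gamma_j$, the bound \eqref{eq:obs} extends \cite[Theorem 2.1]{BEY} to all $\beta>0$ and $\kappa<1$, with rate $N^{-\chi}$ for any $\chi<(1-\kappa)/3$. The power $N^{-1/3}$ in \eqref{eq:coupling} is optimal for $\beta\ne2$ (Proposition \ref{prop:opt}). We make no such claim for the logarithmic factor.

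The proofs rest on a rigidity estimate, whose global form needs no assumption on $\varrho$.

\begin{theorem}[Rigidity]\label{thm:rig}
Let $\beta>0$ and let $V$ be admissible. For any $D>0$ there is $C$ such that, with probability at least $1-N^{-D}$,
\[
\sup_{J\ \mathrm{interval}}\big|\#\{i:\lambda_i\in J\}-N\varrho(J)\big|\le C(\log N)^2,\qquad \max_i\zeta(\lambda_i)\le C\frac{\log N}N.
\]
\end{theorem}

\section{Local equilibrium measures}\label{sec:loc}

In this section we state the two main technical results and prove a comparison lemma. Let $A=0$ be an edge of order $p$ and fix $s>0$. We pass to microscopic coordinates by setting
\[
\ell_N=(sN)^{-1/p},\quad L=\delta/\ell_N,\quad \nu_N(J)=N\varrho(\ell_NJ),\quad \zeta_N(x)=N\zeta(\ell_Nx),\quad x_j^N=\lambda_j^A/\ell_N,
\]
and $\sm_N=\sum_i\delta_{\lambda_i/\ell_N}-\nu_N$.

\begin{theorem}[Rigidity at the edge]\label{thm:edgerig}
There are random variables $Y_N\ge1$ with $\E e^{Y_N}\le C$ such that, almost surely,
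\begin{equation}\label{eq:rig1}
|\sm_N(J)|\le C(Y_N+\log R)^2\quad\text{for all $R\ge2$ and all intervals }J\subset[-R,R],
\end{equation}
\begin{equation}\label{eq:rig2}
x_1^N\ge-CY_N^{1/p},\qquad \big|\#\{j:x_j^N\le t\}-\nu_N([0,t_+])\big|\le C(Y_N+\log\br t)^2\quad\text{for all }t\in\R.
\end{equation}
\end{theorem}

Next we describe the possible limits. Let $\nu(\rd t)=pt^{p-1}\one_{t>0}\rd t$. A \emph{weight} is a measurable function $w\ge0$ with $w=1$ on $(0,\infty)$ and $w(x)\le e^{-c|x|^p}$ for $x<0$. A sequence $x_1\le x_2\le\cdots$ is \emph{rigid} if $\#\{j:x_j\le t\}=t^p+O(\log^2t)$ as $t\to\infty$.

Let $y=(y_j)_{j>K}$ be nondecreasing, with counting function $t^p+O(t^{1/2})$. It creates the external potential
\begin{equation}\label{eq:W}
W_y(x)=\lim_{R\to\infty}\int_{(-\infty,R]}\log\frac{|x-t|}{\br t}\,\Big(\nu-\sum_{j>K}\delta_{y_j}\Big)(\rd t),\qquad x<y_{K+1}.
\end{equation}
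For $x$ in a compact set and $|t|$ large, the kernel is $O(|t|^{-1})$ and its $t$-derivative is $O(t^{-2})$. Hence the limit exists locally uniformly, by integration by parts. The same computation gives $W_y(x)=O(\log^3|x|)$ as $x\to-\infty$ if $y$ is rigid. We put $W_y=+\infty$ on $[y_{K+1},\infty)$. For rigid $y$ with $y_{K+1}>0$ we can therefore define the \emph{local equilibrium measure} on $\R^K$,
\begin{equation}\label{eq:pi}
\pi_y(\rd x)=\frac1{Z_y}\Delta(x)^\beta\prod_{i=1}^Kw(x_i)e^{-\beta W_y(x_i)}\,\rd x,\qquad \Delta(x)=\prod_{i<j}(x_j-x_i)_+.
\end{equation}

\begin{definition}
A Gibbs measure for $(\beta,p,w)$ is a probability measure on rigid sequences such that, for every $K$, on the event $x_{K+1}>0$ the conditional law of $(x_1,\dots,x_K)$ given $y=(x_j)_{j>K}$ is $\pi_y$.
\end{definition}

\begin{theorem}[Uniqueness]\label{thm:uniq}
For any $\beta,p>0$ and any weight $w$, there is at most one Gibbs measure.
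\end{theorem}

Theorems \ref{thm:edgerig} and \ref{thm:uniq} are proved in Sections \ref{sec:rig} and \ref{sec:uniq}. We now record two tools that are used both in Section \ref{sec:rate} and in Section \ref{sec:uniq}.

For a probability density $f$ on $\R^K$, define $R_f:(0,1)^K\to\R^K$ recursively: the $i$-th coordinate of $R_f(\omega)$ is the $\omega_i$-quantile of the conditional law of $x_i$, given the coordinates already found. For uniform $\omega$, the vector $R_f(\omega)$ has density $f$. The construction commutes with translations. The next lemma is a form of Holley's inequality.

\begin{lemma}[Comparison]\label{lem:comp}
Let $\cB,\cB'\subset\R^K$ be such that $x\wedge z\in\cB$ and $x\vee z\in\cB'$ whenever $x\in\cB$, $z\in\cB'$. Consider two probability densities
\[
f=F\one_{\cB}\,\Delta^\beta\prod_iv(x_i),\qquad g=\widetilde F\one_{\cB'}\,\Delta^\beta\prod_iv(x_i),
\]
where $v,F,\widetilde F\ge0$, $F$ is nonincreasing on $\cB$ and $\widetilde F$ is nondecreasing on $\cB'$. Then $R_f\le R_g$ almost everywhere.
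\end{lemma}

\begin{proof}
For $a\le a'$ and $b\le b'$ we have $(b'-a)_+(b-a')_+\le(b-a)_+(b'-a')_+$. Hence $\Delta(x)\Delta(z)\le\Delta(x\wedge z)\Delta(x\vee z)$, and
\begin{equation}\label{eq:holley}
f(x)g(z)\le f(x\wedge z)g(x\vee z).
\end{equation}
The four functions theorem \cite[Theorem 2.1]{KR} states that if $f_1(x)f_2(z)\le f_3(x\wedge z)f_4(x\vee z)$ for nonnegative functions on $\R^n$, then $\int f_1\int f_2\le\int f_3\int f_4$. Applied in the last $K-i$ variables, it shows that the marginals of the first $i$ coordinates also satisfy \eqref{eq:holley}. Suppose that $x_j\le z_j$ for $j<i$, and let $f_i,g_i$ be the corresponding conditional densities of the $i$-th coordinate. Then $f_i(a)g_i(b)\le f_i(b)g_i(a)$ for $b<a$. Integrating over $b\le t<a$ gives $\int_{-\infty}^tg_i\le\int_{-\infty}^tf_i$. So the quantiles are ordered, and we conclude by induction on $i$.
\end{proof}

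A change of variables by an increasing $\mathscr C^2$ diffeomorphism $\tau$ adds $\log q$ to the logarithmic interaction, where $q(x,t)=(\tau(x)-\tau(t))/(x-t)$. The resulting force $\sk=\partial_x\log q$ is continuous and satisfies
\begin{equation}\label{eq:k}
\sk(x,x)=\tfrac12(\log\tau')'(x),\qquad \sk(x,t)=\frac{\tau'(x)/q-1}{x-t},\qquad \partial_t\sk(x,t)=\frac{\tau'(x)\tau'(t)/q^2-1}{(x-t)^2}.
\end{equation}

\section{Edge universality: proof of Theorem \ref{thm:main}}

We keep the notation of Section \ref{sec:loc}. By \eqref{eq:edge}, every weak-$*$ limit point of $e^{-\beta\zeta_N}$ in $L^\infty(\R)$ is a weight.

\begin{proposition}\label{prop:limit}
Assume that $\ell^{-p}\varrho([0,\ell])\to s$, and that $e^{-\beta\zeta_N}\to w$ weakly-$*$ along a subsequence. Then a Gibbs measure $P_w$ for $(\beta,p,w)$ exists, and along this subsequence the finite dimensional distributions of $x^N$ converge to those of $P_w$. The limit satisfies \eqref{eq:rig2} with $\nu$ in place of $\nu_N$, for some $Y$ with $\E e^Y\le C$. If $e^{-\beta\zeta_N}\to w$ in $L^1_{\rm loc}$, the finite dimensional distributions converge in total variation.
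\end{proposition}

\begin{proof}
The first assumption gives $\nu_N\to\nu$ vaguely. By \eqref{eq:rig2}, $(Y_N,x_1^N,x_2^N,\dots)$ is tight. Passing to a further subsequence, we realize all the ensembles on one probability space so that it converges almost surely to some $(Y,x_1,x_2,\dots)$. The bounds \eqref{eq:rig2} and $\E e^{Y_N}\le C$ pass to the limit, so $x$ is rigid.

Fix $K$ and let $y=(x_j)_{j>K}$. Call all rescaled particles other than $x_1^N,\dots,x_K^N$ external, including those to the left of $-L/2$. By \eqref{eq:EL}, the law $\pi^N$ of $(x_1^N,\dots,x_K^N)$ given the external particles has the form \eqref{eq:pi}, with $w$ replaced by $e^{-\beta\zeta_N}\one_{(-L/2,\infty)}$ and $W_y$ replaced by
\[
W^N(x)=\int\log\frac{|x-t|}{\br t}\,\Big(\nu_N-\sum_{a\ \rm external}\delta_a\Big)(\rd t)\quad(x<x_{K+1}^N),\qquad W^N(x)=+\infty\quad(x\ge x_{K+1}^N).
\]
We claim that $e^{-\beta W^N}\to e^{-\beta W_y}$ locally uniformly, almost surely. Let $x$ range over a compact set, and let $R$ be large and not a point of the limit sequence. By \eqref{eq:rig1} and integration by parts, the region $|t|>R$ contributes $O((Y_N+\log R)^2/R)$ to $W^N$, and similarly for $W_y$. In $[-R,R]$ the finitely many external particles converge. The logarithmic potential of $\nu_N|_{[-R,R]}$ converges locally uniformly, because $\nu_N\to\nu$ with densities bounded by $Ct^{p-1}$. This proves the claim.

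The products $\prod_ie^{-\beta\zeta_N(x_i)}$ converge weakly-$*$ in $L^\infty(\R^K)$. Hence, on the event $x_{K+1}>0$, the measure $\pi^N$ conditioned on $[-R,\infty)^K$ converges to $\pi_y$ conditioned on the same set, when tested against any bounded function. Under the $L^1_{\rm loc}$ assumption it converges in total variation. The expected $\pi^N$-measure of the complement of $[-R,\infty)^K$ is $\P(x_1^N<-R)$, which is small uniformly in $N$. Letting $R\to\infty$, we get for bounded $f$
\begin{equation}\label{eq:condconv}
\E\big[\one_{x_{K+1}>0}\,|\pi^N(f)-\pi_y(f)|\big]\to0,
\end{equation}
and under the $L^1_{\rm loc}$ assumption the same with $\|\pi^N-\pi_y\|_{\rm TV}$ inside the expectation.

Take $f$ continuous, and let $g$ be a bounded continuous function of finitely many $x_j$, $j>K$, that vanishes when $x_{K+1}\le0$. By \eqref{eq:condconv}, $\E[f(x_1,\dots,x_K)g(y)]=\E[\pi_y(f)g(y)]$. So the law of $x$ is a Gibbs measure. By Theorem \ref{thm:uniq} it does not depend on the further subsequence. Finally, in the $L^1_{\rm loc}$ case, the total variation distance between the laws of the first $m\le K$ coordinates has upper limit at most $\P(x_{K+1}\le0)$, which tends to $0$ as $K\to\infty$.
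\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $w_\theta(x)=e^{-\beta\theta|x|^p}$ for $x<0$ and $w_\theta(x)=1$ for $x\ge0$. Condition (a) implies that $e^{-\beta\zeta_N}\to w_\theta$ in $L^1_{\rm loc}$. At least one potential satisfies (a): take $\varrho=\nu|_{[0,1]}$, and $V=2u+2\theta(-x)_+^p$ on $\Sigma=[-1,1]$, or $V=2u$ on $\Sigma=[0,1]$ if $\theta=\infty$. So $P_{w_\theta}$ exists by Proposition \ref{prop:limit}, and we define $\fa$ to have this law. The same proposition gives the tail bound and (a)$\Rightarrow$(c). The implication (c)$\Rightarrow$(b) is trivial.

Assume (b). For all but countably many $R\ge2$, the number $\#\{j:x_j^N\le R\}$ converges in law to $\#\{j:\fa_j\le R\}$. With probability at least $3/4$, the former is within $C\log^2R$ of $\nu_N([0,R])$, and the same holds for the latter and $R^p$. Hence $\limsup_N|\nu_N([0,R])-R^p|\le C\log^2R$. Since $\ell_{N+1}/\ell_N\to1$, this gives
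\[
\limsup_{\ell\to0}\Big|\frac{\varrho([0,\ell])}{s\ell^p}-1\Big|\le CR^{-p}\log^2R,
\]
and the first half of (a) follows by letting $R\to\infty$.

Let $w$ be a weak-$*$ limit point of $e^{-\beta\zeta_N}$. Proposition \ref{prop:limit} and (b) give $P_w=P_{w_\theta}$. So the measures \eqref{eq:pi} for the two weights coincide for some $K$ and some $y$ with $y_{K+1}>0$. Comparing them on $\{x_1>0\}$ shows that their normalizations agree. Comparing them on $\{x_1<0<x_2\}$ then shows that $w=w_\theta$. Thus $e^{-\beta\zeta_N}\to w_\theta$ weakly-$*$ along the full sequence.

Now $2\zeta_N(x)=\zeta_{2N}(2^{1/p}x)$, so $(e^{-\beta\zeta_N})^2$ converges weakly-$*$ to $w_\theta(2^{1/p}\,\cdot)=w_\theta^2$. Therefore $e^{-\beta\zeta_N}\to w_\theta$ in $L^2_{\rm loc}$. Using $\ell_{N+1}/\ell_N\to1$ once more, we obtain the second half of (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:TW}]
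Integrating $\int_0^\infty(t-z)^{-1}t^{-1/2}\rd t=\pi(-z)^{-1/2}$ against $z\,\rd z$ and taking real parts gives
\begin{equation}\label{eq:id}
\int_0^\infty\Big(\log\Big|1-\frac xt\Big|+\frac xt\Big)\rd(t^{3/2})=-\pi(-x)_+^{3/2},\qquad x\in\R.
\end{equation}
Let $A=0$ and $s=2\sigma/(3\pi)$. Rescaling $t$ by $|x|$ and using dominated convergence, we get
\[
u(x)-u(0)+x\int\frac{\varrho(\rd t)}t=\int\Big(\log\Big|1-\frac xt\Big|+\frac xt\Big)\varrho(\rd t)=-\pi s(-x)_+^{3/2}+o(|x|^{3/2}).
\]
So $\zeta(x)=v'x+\pi s(-x)_+^{3/2}+o(|x|^{3/2})$, and $v'=0$ because $\zeta$ vanishes to the right of $0$. Thus $A$ is an edge of order $3/2$ and (a) holds with $\theta=\pi$. This applies to $V=x^2/2$ at $A=-2$, with $\sigma=1$, and the theorem of \cite{RRV} quoted in the introduction identifies $\fa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:an}]
For analytic $V$, the support is a finite union of intervals \cite{DKM}. So Lemma \ref{lem:smooth} applies at each left endpoint, with an analytic function $r(x)=r_0x^n(1+O(x))$, $r_0\neq0$. From $\varrho\ge0$ and $\zeta\ge0$ we see that $r_0>0$ and $n=2k$ is even. Integrating \eqref{eq:r} gives (a) with $p=2k+3/2$, $s=r_0/p$ and $\theta=\pi$.
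\end{proof}

\section{Rate of convergence: proof of Theorem \ref{thm:rate}}\label{sec:rate}

Set $A=0$, and let $r$ be as in Lemma \ref{lem:smooth}. By \eqref{eq:edge}, $r(0)>0$. With $\bar r(x)=\int_0^1\sqrt v\,r(xv)\rd v$, we have near $0$
\[
\xi(x)=x\,\bar r(x)^{2/3},\qquad \xi'=\tfrac23\,r\,\bar r^{-1/3}\in\mathscr C^{1,1/4},\qquad \xi'(0)=s^{2/3}.
\]
So $\xi$ has an increasing inverse $\tau\in\mathscr C^{2,1/4}([-d,d])$ for some small $d>0$, with $\tau(-d)>-\delta/2$. In \eqref{eq:k} we have
\[
\tau'(x)\tau'(t)-q^2=(\tau'(x)-q)(\tau'(t)-q)+q\,(\tau'(x)+\tau'(t)-2q)=O(|x-t|^{5/4}),
\]
and therefore
\begin{equation}\label{eq:kBV}
|\sk(x,x)|+\int_{-d}^d|\partial_t\sk(x,t)|\,\rd t\le C,\qquad |x|\le d.
\end{equation}
Let $t_j=(j/N)^{2/3}$, $K=\lfloor c_0N\rfloor$ and $n=2K$, where $c_0$ is so small that $t_n\le d/2$. For $\Gamma=C(\log N)^2$, with $C$ large depending on $D$, define the intervals
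\[
J_j=\big\{t\ge-(\Gamma/N)^{2/3}:\ |Nt_+^{3/2}-j|\le\Gamma\big\}.
\]

\medskip\noindent\emph{Step 1: the conditional densities.}
We treat two systems in parallel. The first is the log-gas, with background measure $N\varrho$ and $z_j=\xi(\lambda_j^A)$. The second consists of the points $z_j=N^{-2/3}\fa_j$, with background $N\rd(t^{3/2})$; for this system we read $\tau$ as the identity, so that $\sk=0$. In both cases let
\[
\sm_{\rm near}=\sum_{j\le n}\delta_{z_j}-N\one_{[0,t_n]}\,\rd(t^{3/2}).
\]
Let $\sm_{\rm far}$ be the counting measure of all points other than $\tau(z_1),\dots,\tau(z_n)$, minus the background outside $\tau([0,t_n])$.

With probability at least $1-N^{-D}/2$ we have
\begin{equation}\label{eq:good}
z_j\in J_j\ \text{ for }j\le n,\qquad \Big|\int\frac{\sm_{\rm far}(\rd t)}{\tau(z)-t}\Big|\le C\Gamma\ \text{ for }-d\le z\le t_{3K/2}.
\end{equation}
Indeed, the first condition follows from Theorem \ref{thm:rig} for the first system, and from Proposition \ref{prop:limit} on the event $Y\le C\log N$ for the second. It implies that $\sm_{\rm near}$, which has total mass zero, gives mass $O(\Gamma)$ to every interval. By the same two results, $\sm_{\rm far}$ then gives mass $O(\Gamma+\log^2R)$ to intervals in $[-R,R]$. Its support is at distance at least $c$ from $\tau(z)$, so integration by parts gives the second condition.

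Condition on \eqref{eq:good} and on all points except those with labels $1,\dots,K$, and write $y_j=z_j$ for $K<j\le n$. The second condition in \eqref{eq:good} does not involve $z_1,\dots,z_K$. So these points have a density on the convex set $\cB=\{z_1<\dots<z_K<y_{K+1},\ z_j\in J_j\}$, which we write as
\[
f(z)=e^{G(z)}\Delta(z)^\beta\prod_{i\le K}\Big(e^{-\beta N\cU(z_i)}\prod_{j=K+1}^n(y_j-z_i)^\beta\Big),\qquad \cU(z)=\pi(-z)_+^{3/2}+\int_0^{t_n}\log|z-t|\,\rd(t^{3/2}).
\]
In the first system, $\tau$ maps $\rd(t^{3/2})$ to $\varrho$ and $\zeta(\tau(z))=\pi(-z)_+^{3/2}$. Using \eqref{eq:EL} for the first system and \eqref{eq:pi} for the second, we find
\[
\partial_iG=(2-\beta)\sk(z_i,z_i)+\beta\int\sk(z_i,t)\,\sm_{\rm near}(\rd t)+\beta\tau'(z_i)\int\frac{\sm_{\rm far}(\rd t)}{\tau(z_i)-t}.
\]
By \eqref{eq:kBV} and \eqref{eq:good}, $|\partial_iG|\le C_0\Gamma$ on $\cB$. Moreover, \eqref{eq:id} gives
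\begin{equation}\label{eq:convex}
\cU''(z)=\int_{t_n}^\infty\frac{\rd(t^{3/2})}{(t-z)^2}\ge c_1,\qquad -d\le z<t_n.
\end{equation}

\medskip\noindent\emph{Step 2: comparison with a translate.}
Let $f,G,y,\cB$ refer to one system and $\tilde f,\widetilde G,\tilde y,\widetilde\cB$ to the other. For $K<j\le n$ the length of $J_j$ is $O(\Gamma/N)$. So we can choose $\eta=C\Gamma/N$ such that $|y_j-\tilde y_j|\le\eta$ and $\beta c_1N\eta\ge2C_0\Gamma$. Let $g$ be the translate of $\tilde f$ by $(\eta,\dots,\eta)$, and let $\cB'$ be the corresponding translate of $\widetilde\cB$. We apply Lemma \ref{lem:comp} to $f$ and $g$, with
\[
v(z)=e^{-\beta N\cU(z)+C_0\Gamma z}\prod_{j=K+1}^n(\tilde y_j+\eta-z)_+^\beta.
\]
The condition on $\cB,\cB'$ holds because each bound defining $\cB'$ lies to the right of the corresponding bound for $\cB$. The two factors are
\begin{align*}
F(z)&=e^{G(z)-C_0\Gamma\sum_iz_i}\prod_{i,j}\Big(\frac{y_j-z_i}{\tilde y_j+\eta-z_i}\Big)^\beta,\\
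\widetilde F(z)&=\exp\Big(\widetilde G(z_1-\eta,\dots,z_K-\eta)-C_0\Gamma\sum_iz_i+\beta N\sum_i\big(\cU(z_i)-\cU(z_i-\eta)\big)\Big).
\end{align*}
The first is nonincreasing because $y_j\le\tilde y_j+\eta$. The second is nondecreasing by \eqref{eq:convex}. Hence $R_f\le R_{\tilde f}+\eta$ coordinatewise, and by symmetry $\|R_f-R_{\tilde f}\|_\infty\le\eta$.

We sample the two sets of conditioning points independently, and then use the same uniform vector in $R_f$ and $R_{\tilde f}$. This couples the two systems, each conditioned on \eqref{eq:good}, so that $\max_{j\le K}|z_j-\tilde z_j|\le\eta$. Removing the conditioning proves \eqref{eq:coupling}.

Finally, $\gamma_j=\tau(t_j)$, and for $z_j\in J_j$ we have
\[
s^{2/3}\big(\tau(z_j)-\tau(t_j)\big)=z_j-t_j+O\big(|z_j-t_j|(|z_j|+t_j)\big)=z_j-t_j+O(\Gamma/N).
\]
So, in the coupling with $D=1$, the arguments of $O$ in \eqref{eq:obs} differ by at most $C\Gamma(k/N)^{1/3}$ with probability at least $1-1/N$. This proves \eqref{eq:obs}.\qed

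\section{Rigidity: proof of Theorems \ref{thm:rig} and \ref{thm:edgerig}}\label{sec:rig}

\subsection{Statement of the general estimate}

Both theorems follow from one estimate, applied on two different scales. In this subsection and the next, $\nu$ is any measure on $\R$ of mass $N$ with compact support $S$, $U(z)=\int\log|z-t|\nu(\rd t)$, and $\zeta:\R\to[0,\infty]$ is measurable. We consider $N$ unordered particles with a probability density proportional to
\[
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_ie^{-\beta(U+\zeta)(\lambda_i)},
\]
and set $\sm=\sum_i\delta_{\lambda_i}-\nu$. Fix $p>0$ and $\alpha\in(0,1]$. For parameters $B\ge2$ and $L\ge0$, put $r(x)=(B\br x^p)^{-1/\alpha}$ and assume:
\begin{enumerate}
\item[(R1)] $\nu([x-t,x+t])\le B\br x^pt^\alpha$ for $x\in\R$ and $0<t\le1$;
\item[(R2)] for each $x\in S$, we have $\zeta\le1$ on $[x-r(x),x]$ or on $[x,x+r(x)]$;
\item[(R3)] $[0,L]\subset S\subset[-B(1+L),B(1+L)]$;
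\item[(R4)] $\nu([-R,R])\ge\min(N,R^p/B)$ for $R\ge1$.
\end{enumerate}

\begin{proposition}\label{prop:rig}
There is a constant $C$, depending only on $\beta,p,\alpha$, such that the following holds for $N\ge C$. There is a random variable $Y\ge\log(2B)$ with $\E e^Y\le CB^2$ such that, almost surely,
\begin{align}
\zeta(\lambda_j)&\le C(Y+\log\br{\lambda_j})&&\text{for all }j,\label{eq:conf}\\
|\sm(J)|&\le C(Y+\log R)^2&&\text{for all $R\ge2$ and all intervals }J\subset[-R,R].\label{eq:disc}
\end{align}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:rig}}

We study the potential of $\sm$,
\[
\Phi(z)=\sum_j\log|z-\lambda_j|-U(z).
\]
It is harmonic near infinity, where it vanishes. By (R1), $U$ is continuous, and for $x\in\R$ and $|\re z-x|\le1$,
\begin{equation}\label{eq:green}
\int\log_+\frac{2r(x)}{|z-t|}\,\nu(\rd t)\le\int_0^{2r(x)}B\br{\re z}^pt^{\alpha-1}\rd t\le C.
\end{equation}
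This bounds the Green potential of $\nu$ in the disc $D_x=\{|z-x|<r(x)\}$. So $U$ differs from a harmonic function on $D_x$ by at most $C$. Consequently there is a holomorphic function $F_x$ on $D_x$ with
\begin{equation}\label{eq:F}
C^{-1}e^{\Phi}\le|F_x|\le Ce^{\Phi}.
\end{equation}

\medskip\noindent\emph{Step 1: upper bound.}
Let $H(z)=\min\{2\log|1+\sqrt{-z}|,\log(1+L)\}$, where $\re\sqrt{-z}\ge0$. We have $1+|z|\le|1+\sqrt{-z}|^2\le2(1+|z|)$. So $H$ is continuous, constant for $|z|\ge L$, superharmonic off $[0,L]$, and of bounded oscillation on unit discs. Also $H(z)\le\log(2\br z)$ everywhere, and $H(x)\ge\log\br x-\log(2B)$ on $S$ by (R3).

Define $C_0$ by $\beta C_0=p+2+\beta+p/\alpha$, and let $M=\max_S(\Phi-C_0H)$ be attained at $x_0$. The function $\Phi-C_0H$ is subharmonic off $S$, also at infinity. By the maximum principle,
\begin{equation}\label{eq:upper}
\Phi(z)\le M+C_0H(z)\le M+C\log\br z,\qquad z\in\C.
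\end{equation}
In particular $|F_{x_0}|\le C|F_{x_0}(x_0)|$ on $D_{x_0}$. By Cauchy's estimate, $|F_{x_0}(z)|\ge\frac12|F_{x_0}(x_0)|$ for $|z-x_0|\le cr(x_0)$. With (R2) and the choice of $C_0$, this gives
\begin{equation}\label{eq:I}
I:=\int_\R e^{\beta(\Phi-\zeta)(x)}\br x^{-p-2-\beta}\rd x\ge c\,r(x_0)\br{x_0}^{-p-2-\beta}e^{\beta M+\beta C_0H(x_0)}\ge B^{-C}e^{\beta M}.
\end{equation}

\medskip\noindent\emph{Step 2: lower bound near the particles.}
Let $\Phi_j(z)=\Phi(z)-\log|z-\lambda_j|$. The conditional density $f_j$ of $\lambda_j$, given the other particles, is proportional to $e^{\beta(\Phi_j-\zeta)}$. Define
\[
X=\sum_j\frac{\br{\lambda_j}^{-2}}{f_j(\lambda_j)}\int f_j(x)\br x^{-p-2}\rd x,\qquad Y=\log\big(B(2+X)\big),\qquad Y_z=Y+\log\br z.
\]
Given the other particles, the fraction has expectation at most $\int\br x^{-2}\rd x=1$. Hence
\begin{equation}\label{eq:EX}
\E X\le\E\sum_j\br{\lambda_j}^{-p-2}\le N.
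\end{equation}
Since $|x-\lambda_j|\le\br x\br{\lambda_j}$, we have $X\ge\br{\lambda_j}^{-2-\beta}Ie^{-\beta(\Phi_j-\zeta)(\lambda_j)}$. So \eqref{eq:I} gives
\begin{equation}\label{eq:der}
\Phi_j(\lambda_j)\ge M+\zeta(\lambda_j)-CY_{\lambda_j}.
\end{equation}
The function $F=F_{\lambda_j}$ vanishes at $\lambda_j$, and $\log|F'(\lambda_j)|=\Phi_j(\lambda_j)+O(1)$ by \eqref{eq:F}. Since $r(\lambda_j)\ge e^{-CY_{\lambda_j}}$, the bound \eqref{eq:upper} and Cauchy's estimate give $|F'|+|F''|\le e^{M+CY_{\lambda_j}}$ for $|z-\lambda_j|\le r(\lambda_j)/2$. Comparing the bound on $F'$ with \eqref{eq:der} proves \eqref{eq:conf}.

Let $r_j=e^{-C_1Y_{\lambda_j}}$ with $C_1$ large. By \eqref{eq:der} and the bound on $F''$, we have $|F(z)|\ge\frac12|F'(\lambda_j)||z-\lambda_j|$ for $|z-\lambda_j|\le r_j$. Therefore
\begin{equation}\label{eq:near}
\Phi(z)\ge M-CY_z+\log|z-\lambda_j|,\qquad |z-\lambda_j|\le r_j.
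\end{equation}

\medskip\noindent\emph{Step 3: lower bound everywhere.}
Let $\Omega$ be the complement of the union of the closed discs in \eqref{eq:near}. On $\partial\Omega$ we have $\Phi\ge M-C_2Y_z$ for some $C_2\ge1$. By (R4), there is a measure $\nu_0\le\nu$ of mass $C_2$ supported in $[-R_0,R_0]$, where $R_0=(C_2B)^{1/p}$. Its potential $U_0$ satisfies
\[
|U_0(z)-C_2\log\br z|\le C\log B,\qquad z\in\C;
\]
for the lower bound when $|z|\le2R_0$, use \eqref{eq:green} with $x=\re z$. The function $\Phi+U_0$ is superharmonic in $\Omega$ because $\nu_0\le\nu$. It tends to $+\infty$ at infinity and is at least $M-CY$ on $\partial\Omega$. By the minimum principle, $\Phi\ge M-CY_z$ in $\Omega$. Together with \eqref{eq:upper} and \eqref{eq:near}, this proves
\begin{equation}\label{eq:Phi}
|\Phi(z)-M|\le CY_z+\log_+\frac1{|\im z|},\qquad z\in\C\setminus\R.
\end{equation}

\medskip\noindent\emph{Step 4: counting the particles.}
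Let $R\ge2$ and $0<h\le2R$. Call $f$ a bump of width $h$ if it is supported in an interval of length $Ch$ inside $[-CR,CR]$, and $|f|+h^2|f''|\le C$. Extend it to $\C$ as $\tilde f(x+\mathrm iy)=f(x)\chi_0(y/h)$, where $\chi_0$ is a fixed smooth cutoff with $\chi_0(0)=1$. Since $\nabla^2\Phi=2\pi\sm$, the bound \eqref{eq:Phi} gives
\begin{equation}\label{eq:bump}
\Big|\int f\,\rd\sm\Big|=\frac1{2\pi}\Big|\int_\C(\Phi-M)\nabla^2\tilde f\Big|\le C\big(Y+\log R+\log_+(1/h)\big).
\end{equation}
With $h=R$, this and (R1) yield $\#\{j:|\lambda_j|\le R\}\le C(BR^{p+1}+Y)$. Summing over dyadic $R$, we get $\sum_j\br{\lambda_j}^{-p-2}\le C(B+Y)$. By \eqref{eq:EX} and Jensen's inequality,
\[
\E X\le CB+C\log(2+\E X).
\]
As $\E X$ is finite, it follows that $\E X\le CB$, that is, $\E e^Y\le CB^2$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $a,b\in[-2R,2R]$, put $f_h(t)=\chi(\frac{t-a}h)-\chi(\frac{t-b}h)$. Then $f_h-f_{2h}$ is a difference of two bumps of width $h$, and $f_h$ is itself a bump when $R\le h\le2R$. Let $h_0=r(R)$, so that $\log(R/h_0)\le C(Y+\log R)$. Summing \eqref{eq:bump} over dyadic widths gives $|\int f_{h_0}\rd\sm|\le C(Y+\log R)^2$. The indicator of an interval $J\subset[-R,R]$ lies between two functions of the form $f_{h_0}$ that differ only within distance $h_0$ of the endpoints of $J$. By (R1), their $\nu$-integrals differ by at most $2$. This proves \eqref{eq:disc}.\qed

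\subsection{Verification of the assumptions}

We return to an admissible potential $V$ and the notation of \eqref{eq:EL}.

\begin{lemma}\label{lem:holder}
There is $\alpha\in(0,1/2)$ such that $\varrho(J)\le C|J|^\alpha$ for every interval $J$, and $\zeta(t)\le C|t-x|^\alpha$ for $x\in S$, $t\in\Sigma$, $|t-x|\le1$.
\end{lemma}

\begin{proof}
Let $\alpha<1/2$ be a H\"older exponent of $V$ on the points of $\Sigma$ within distance $1$ of $S$. Fix $d\le1$ with $2d\le|\Sigma|$. Given $x\in S$, we may assume by symmetry that $[x,x+d]\subset\Sigma$. On this segment, \eqref{eq:EL} gives $u(t)-u(x)\le\frac12(V(t)-V(x))\le C|t-x|^\alpha$. On the circle $|z-x|=d$ we have $u(z)-u(x)\le C$. The function $\re(x-z)^\alpha$ is harmonic in the disc slit along the segment, and it is at least $\cos(\pi\alpha)|z-x|^\alpha$. By the maximum principle, $u(z)-u(x)\le C|z-x|^\alpha$ for $|z-x|\le d$. Jensen's formula then gives, for $t\le d/2$,
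\[
\varrho([x-t,x+t])\log2\le\frac1{2\pi}\int_0^{2\pi}u(x+2te^{\mathrm i\varphi})\,\rd\varphi-u(x)\le Ct^\alpha.
\]
This proves the first claim. It implies $u(z')-u(z)\le\int\log\big(1+\frac{|z-z'|}{|z-t|}\big)\varrho(\rd t)\le C|z-z'|^\alpha$ for all $z,z'$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rig}]
Translate so that $0\in S$. By Lemma \ref{lem:holder}, the pair $(N\varrho,N\zeta)$ satisfies (R1)--(R4) with $p=1$, $L=0$ and $B=CN$. By Markov's inequality, $Y\le C\log N$ with probability at least $1-N^{-D}$. Since $\zeta(x)\ge c\log|x|$ for large $|x|$, on this event \eqref{eq:conf} confines all particles to a fixed compact set. Both claims now follow from \eqref{eq:conf} and \eqref{eq:disc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edgerig}]
Decrease $\alpha$ so that $\alpha\le p$. We claim that $(\nu_N,\zeta_N)$ satisfies (R1)--(R4) with $L=\delta/\ell_N$ and with $B$ \emph{independent of $N$}. For $|x|\le L/2$, (R1) and (R2) follow from \eqref{eq:edge}, since $\zeta_N=0$ on $[0,L]$. For $|x|\ge L/2$ we have $N\le C\br x^p$, so they follow from Lemma \ref{lem:holder}. Conditions (R3) and (R4) hold because $\supp\nu_N\subset[-CL,CL]$ and $\nu_N([0,R])\ge cR^p$ for $R\le L$.

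Now \eqref{eq:disc} is \eqref{eq:rig1}. Since $\zeta_N(x)\ge c|x|^p$ on $[-L,0]$, the bound \eqref{eq:conf} gives $x_1^N\ge-CY^{1/p}$. The remaining bound in \eqref{eq:rig2} is \eqref{eq:rig1} for $J=(-L/2,t]\cap[-CY^{1/p},\infty)$.
\end{proof}

\section{Uniqueness of the Gibbs measure: proof of Theorem \ref{thm:uniq}}\label{sec:uniq}

Again $\nu(\rd t)=pt^{p-1}\one_{t>0}\rd t$. Let $P$ and $\widetilde P$ be Gibbs measures. For $Q\ge1$, let $\Omega_Q$ be the set of nondecreasing sequences with $x_j\in J_j$ for all $j$, where now
\[
J_j=\{t\ge-Q:\ |t_+^p-j|\le Q\log^2(j+1)\}.
\]
These sets increase to the set of rigid sequences. Fix $Q$ so large that both measures charge $\Omega_Q$. Constants below may depend on $Q$, but not on the parameters $\e$ and $K$. On $\Omega_Q$ we have
\begin{equation}\label{eq:count}
|\#\{j:x_j\le t\}-t_+^p|\le C\log^2\br t,\qquad t\in\R.
\end{equation}

\medskip\noindent\emph{Step 1: the deformation.}
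Fix $0<b<\min(p,1/2)$ and a smooth function $\phi\ge0$ with $\phi=0$ on $(-\infty,1]$ and $\phi(t)=t^b$ for $t\ge2$. For small $\e>0$, define
\[
\tau(t)=t\quad(t\le1),\qquad \tau(t)=(t^p-\e\phi(t))^{1/p}\quad(t\ge1).
\]
The $n$-th derivative of $\tau(t)-t$ is $O(\e\br t^{1-n})$ for $0\le n\le3$. So $\tau$ is an increasing diffeomorphism of $\R$. Its inverse $T$ satisfies $T(t)\ge t$ and maps $\nu$ to $\nu'=\nu-\e\phi'(t)\rd t$. The kernel \eqref{eq:k} satisfies
\begin{equation}\label{eq:kbound}
|\sk(x,t)|\le\frac{C\e}{\br x+\br t},\qquad |\partial_t\sk(x,t)|\le\frac{C\e}{(\br x+\br t)^2}.
\end{equation}
For $|x-t|\le\br x/2$ this follows by differentiating $q=\int_0^1\tau'(t+v(x-t))\rd v$. Otherwise it follows from \eqref{eq:k}, since $q$ and $\tau'$ are $1+O(\e)$.

For $t\ge2$ we have $T(t)^p\ge t^p+\e t^b$. So for all $K$ large enough, depending on $\e$,
\[
\min J_j>2,\qquad T(\min J_j)\ge\max J_j\qquad\text{for }j>K.
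\]
Let $y$ and $\tilde y$ be the tails, with indices $j>K$, of two sequences in $\Omega_Q$, and put $y'_j=T(\tilde y_j)$. Then $y'\ge y$. The counting function of $y'$ is $t^p+O(t^b)$, so $W_{y'}$ is defined. Let
\[
\cB_0=\{x_1<\dots<x_K:\ x_j\in J_j\},\qquad \cB=\cB_0\cap\{x_K<y_{K+1}\},\qquad \cB'=T(\cB_0)\cap\{z_K<y'_{K+1}\},
\]
where $T$ acts on each coordinate. The sets $\cB,\cB'$ are convex and satisfy the condition of Lemma \ref{lem:comp}. Assume that $\pi_y$ and $\pi_{\tilde y}$ charge $\cB_0$. We will compare $\pi_y(\cdot\,|\cB_0)$ with the image of $\pi_{\tilde y}(\cdot\,|\cB_0)$ under $T$, taking $v=we^{-\beta W_{y'}}$ in that lemma.

For the first measure, $F$ is proportional to $\prod_ie^{\beta(W_{y'}-W_y)(x_i)}$. If $x<x'<y_{K+1}$, then $t\mapsto\log\frac{t-x'}{t-x}$ is negative and increasing for $t>x'$. As $y'\ge y$, it follows from \eqref{eq:W} that $W_{y'}-W_y$ is nonincreasing. Hence $F$ is nonincreasing on $\cB$.

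\medskip\noindent\emph{Step 2: the force created by the deformation.}
Since $w\circ\tau=w$, the second measure has density $e^G\Delta^\beta\prod_iv(z_i)$ on $\cB'$, where up to a constant
\[
G(z)=\sum_i\log\tau'(z_i)+\beta\sum_{i<j\le K}\log q(z_i,z_j)+\beta\sum_i\big(W_{y'}(z_i)-W_{\tilde y}(\tau(z_i))\big).
\]
Substituting $\tau(t)$ for $t$ in the definition of $W_{\tilde y}$, we find, with constants $c_R$ independent of $x$,
\[
W_{y'}(x)-W_{\tilde y}(\tau(x))=\lim_{R\to\infty}\Big[\int_{(-\infty,R]}\log q(x,t)\Big(\sum_{j>K}\delta_{y_j'}-\nu'\Big)(\rd t)+\e\int_0^R\log|x-t|\,\phi'(t)\rd t+c_R\Big].
\]
By \eqref{eq:count} and \eqref{eq:kbound}, the $x$-derivatives converge locally uniformly too. Writing $z_j=y_j'$ for $j>K$, we obtain
\begin{equation}\label{eq:force}
\partial_iG=(2-\beta)\sk(z_i,z_i)+\beta\int\sk(z_i,t)\Big(\sum_{j\ge1}\delta_{z_j}-\nu'\Big)(\rd t)+\beta\e\ \mathrm{p.v.}\!\int\frac{\phi'(t)}{z_i-t}\,\rd t.
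\end{equation}
For $z\in\cB'$, the sequence $(\tau(z_j))_{j\ge1}$ belongs to $\Omega_Q$. So the distribution function of $\sum_j\delta_{z_j}-\nu'$ is $O(\log^2\br t)$. By \eqref{eq:kbound} and integration by parts, the first two terms in \eqref{eq:force} are $O(\e\br{z_i}^{-1}\log^2\br{z_i})$. The principal value is a continuous function of $z_i$, and
\[
\mathrm{p.v.}\!\int\frac{\phi'(t)}{x-t}\,\rd t=\mathrm{p.v.}\!\int_0^\infty\frac{bt^{b-1}}{x-t}\,\rd t+O(x^{-1})=\pi b\cot(\pi b)\,x^{b-1}+O(x^{-1}),\qquad x\to+\infty.
\]
Because $0<b<1/2$, this is positive and dominates the other terms for large $z_i$. As $z_i\ge-Q$, there are constants $C_1,R_1$ such that
\[
\partial_iG\ge-C_1\e\,\one_{z_i<R_1}\quad\text{on }\cB'.
\]

\medskip\noindent\emph{Step 3: conclusion.}
Let $G_1(z)=C_1\e\sum_i\min(z_i-R_1,0)$. Then $G+G_1$ is nondecreasing on $\cB'$. Also $|G_1|\le C\e$ there, because $z_i\ge\min J_i$ allows only a bounded number of coordinates below $R_1$. Apply Lemma \ref{lem:comp} with $\widetilde F$ proportional to $e^{G+G_1}$. For any bounded, continuous, nondecreasing function $f\ge0$ of the first $m\le K$ coordinates, we get
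\[
\pi_y(f\,|\,\cB_0)\le e^{C\e}\,\pi_{\tilde y}(f\circ T\,|\,\cB_0).
\]
Under $P(\cdot\,|\Omega_Q)$, the conditional law of the first $K$ points given $y$ is $\pi_y(\cdot\,|\cB_0)$, and likewise for $\widetilde P$. Averaging over $y$ and $\tilde y$ gives
\[
P(f\,|\,\Omega_Q)\le e^{C\e}\,\widetilde P(f\circ T\,|\,\Omega_Q).
\]
This inequality no longer involves $K$. Letting $\e\to0$ and then $Q\to\infty$, we find $P(f)\le\widetilde P(f)$. By symmetry equality holds, and such functions $f$ determine the law.\qed

\appendix

\section{The equilibrium measure near a smooth edge}

The following local form of a classical representation uses \eqref{eq:EL} only near $A$.

\begin{lemma}\label{lem:smooth}
Suppose that $V$ is $\mathscr C^3$ near $A$ and that $S\cap(A-\delta,A+\delta)=[A,A+\delta)$. Then there is a function $r$ of class $\mathscr C^{1,1/4}$ near $0$, analytic if $V$ is analytic near $A$, such that for small $x>0$
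\begin{equation}\label{eq:r}
\varrho(A+x)=\sqrt x\,r(x),\qquad \zeta'(A-x)=-\pi\sqrt x\,r(-x).
\end{equation}
\end{lemma}

\begin{proof}
Let $A=0$ and let $d>0$ be small. On the disc $|z|<d$ slit along $[0,d)$, with $x=\re z$, consider the holomorphic function
\[
\Psi(z)=\frac{\sqrt{-z}}{2\pi}\int_0^{2d}\frac{V'(t)\,\rd t}{(t-z)\sqrt t}=\frac{V'(x)}2+\pi\sqrt{-z}\,r_1(z),
\]
where
\[
2\pi^2r_1(z)=\int_0^{2d}\frac{V'(t)-V'(x)}{t-z}\frac{\rd t}{\sqrt t}-V'(x)\int_{2d}^\infty\frac{\rd t}{(t-z)\sqrt t}.
\]
The function $r_1$ is continuous in the full disc and real on the real axis. So $\re\Psi=V'/2$ on both sides of the slit. By \eqref{eq:EL}, the harmonic function $u(z)-\re\int_0^z\Psi$ is constant on the slit, and it is symmetric under conjugation. By Schwarz reflection in the variable $\sqrt{-z}$, it is a constant plus the real part of an odd power series in $\sqrt{-z}$ with real coefficients. Differentiating,
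\[
\int\frac{\varrho(\rd t)}{z-t}=\frac{V'(x)}2+\frac a{\sqrt{-z}}+\pi\sqrt{-z}\,r(z),
\]
where $a\in\R$ and $r-r_1$ is holomorphic in the disc and real on the real axis. The condition $\varrho\ge0$ forces $a\le0$, and $\zeta\ge0$ forces $a\ge0$. Taking boundary values gives \eqref{eq:r}.

If $V$ is analytic, so is the restriction of $r_1$ to the real axis. In general, $g(x,t)=\partial_x\frac{V'(t)-V'(x)}{t-x}$ is bounded and $|\partial_xg|\le C/|t-x|$. Hence $|g(x,t)-g(x',t)|\le C|x-x'|^{1/4}|t-x|^{-1/4}$. Integrating against $t^{-1/2}\rd t$ shows that $r\in\mathscr C^{1,1/4}$.
\end{proof}

\section{Two examples}

\begin{proposition}\label{prop:opt}
If $\beta\ne2$, then \eqref{eq:coupling} with $D=1$ fails for some potential when $CN^{-1/3}(\log N)^2$ is replaced by any $o(N^{-1/3})$.
\end{proposition}

\begin{proof}
Let $V_1(z)=z^2/2$ on $[-3,3]$ and $T(z)=1/(4-z)$. Define $V_2$ on $T([-3,3])$ by $V_2\circ T=V_1+\log T'$. From $|T(z)-T(t)|^2=T'(z)T'(t)|z-t|^2$ we see that $T$ maps $\varrho_1$ to $\varrho_2$ and that $\zeta_2\circ T=\zeta_1$. So $\xi_2\circ T=\xi_1$ at the left edges. The same identity shows that the pullback of $\mu_{V_2}$ by $T$ is proportional to $\prod_iT'(z_i)^{1-\beta/2}\mu_{V_1}$.

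Let $\beta<2$. Since $(\log T')'\ge2/7$, Lemma \ref{lem:comp} shows that, for small $c>0$, this pullback stochastically dominates the probability measure proportional to $e^{\beta c\sum_iz_i/2}\mu_{V_1}$. The latter is the Gaussian ensemble translated by $c/N$ and conditioned to lie in $[-3,3]$. By Theorem \ref{thm:rig}, this conditioning, like the one in $\mu_{V_1}$, changes probabilities by $O(1/N)$. Since $N^{2/3}(\lambda_1+2)$ is tight in the Gaussian ensemble, the values of $\E\arctan(N^{2/3}\xi(\lambda_1^A))$ for $V_2$ and $V_1$ differ by at least $c'N^{-1/3}$. They cannot both be within $o(N^{-1/3})$ of $\E\arctan\fa_1$. For $\beta>2$ the translation is to the left.
\end{proof}

The facts \eqref{eq:EL} and Definition \ref{def:edge} make sense for merely continuous potentials, but Theorem \ref{thm:main} does not extend to them.

\begin{proposition}\label{prop:cont}
For any $\beta>0$ there is a continuous potential $V$, equal to $x^2/2$ outside $I=(-5,-4)$, with an edge $A\ge-2$ of order $3/2$ that satisfies (a) with $\theta=\pi$, such that $N^{2/3}(\lambda_1^A-A)$ is not tight.
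\end{proposition}

\begin{proof}
For a lower semicontinuous potential $W$, let $g_W=u+c_W$, so that $\zeta_W=W/2-g_W$. By \cite[Theorem I.4.1]{ST}, $g_W$ is the largest subharmonic function that is harmonic and at most $\log|z|+O(1)$ near infinity, and at most $W/2$ on $\R$ outside a set of capacity zero. So $g_W$ is nondecreasing in $W$, and $\|g_W-g_{W'}\|_\infty\le\|W-W'\|_\infty$.

Lower $x^2/2$ smoothly inside $I$ to a potential $V_0$ whose equilibrium measure is still the semicircle, but with $\zeta_{V_0}(x_0)=0$ for some $x_0\in I$. We consider potentials with $V_0-\e\one_I\le W\le V_0$, where $\e$ is so small that $\varrho_W$ charges $(-2,2)$. On $(-4,\infty)$, where $W$ is smooth, \eqref{eq:EL} holds pointwise \cite[Theorem I.5.1]{ST}. There we also have $\zeta_W\ge\zeta_{V_0}$, and $\zeta_W''\ge1/2$ off the support. So in $(-4,\infty)$ the support and the zero set of $\zeta_W$ are one and the same interval $[A_W,B_W]\subset[-2,2]$. Lemma \ref{lem:smooth} applies at $A_W$, and $r(0)>0$ because $\zeta_W(A_W-x)\ge x^2/4$. Hence $A_W$ is an edge of order $3/2$ that satisfies (a) with $\theta=\pi$.

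If $W'\le W$, then $A_{W'}\ge A_W$, and we claim that the inequality is strict unless $g_{W'}=g_W$. Otherwise $g_W-g_{W'}$ would be a positive harmonic function on a slit disc around $A_W$. By Hopf's lemma in the variable $\sqrt{A_W-z}$, it would be at least $c\sqrt x$ at $A_W-x$. This contradicts $g_W-g_{W'}\le\zeta_{W'}=O(x^{3/2})$ at that point.

We construct locally Lipschitz potentials $V_0\ge V_1\ge\cdots$ inductively, with $\e_k=2^{-k-1}\e$. Given $V_k$, the function $\zeta_{V_k}$ vanishes somewhere in $I$. If it did not, $\varrho_{V_k}$ would satisfy \eqref{eq:EL} for $V_0$, and then $\zeta_{V_k}(x_0)\le\zeta_{V_0}(x_0)=0$. So we can choose a compact set $E_k\subset I\cap\{\zeta_{V_k}<\e_k/2\}$ of Lebesgue measure zero and positive capacity. Then $W_k=V_k-\e_k\one_{E_k}$ has $g_{W_k}\ne g_{V_k}$, so that $d_k=A_{W_k}-A_{V_k}>0$.

By Theorem \ref{thm:rig}, there is $N_k\ge(k/d_k)^{3/2}$ such that under $\mu_{V_k}^{(N_k)}$ the interval $[A_{V_k},A_{V_k}+d_k/2]$ contains a particle with probability at least $3/4$. Put $V_{k+1}=V_k-\e_kf_k$, where $f_k$ is Lipschitz and $\one_{E_k}\le f_k\le\one_I$. We take the support of $f_k$ to have so small a measure that $\mu_{V_{k+1}}^{(N_j)}$ and $\mu_{V_k}^{(N_j)}$ are within $2^{-k-3}$ in total variation for all $j\le k$.

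The uniform limit $V=\lim V_k$ is continuous and satisfies $V\le W_k$. So $A=A_V\ge A_{V_k}+d_k$ for every $k$. Also $A_{V_k}\to A$, because $\zeta_{V_k}\to\zeta_V$ uniformly. For large $k$, under $\mu_V^{(N_k)}$ we therefore have $N_k^{2/3}(\lambda_1^A-A)\le-k/2$ with probability at least $1/2$.
\end{proof}

\end{document}
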